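\documentclass[12pt]{article}
\usepackage{amsthm,amssymb,amsmath}
\usepackage{fullpage}
\usepackage[T1]{fontenc}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\jet}{\mathsf{j}}
\newcommand{\eps}{\varepsilon}
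\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\tr}{tr}
\newcommand{\norm}[1]{\lVert#1\rVert}

\begin{document}

\title{Pure Point Spectrum for Two-Frequency Schr\"odinger Operators
at Every Diophantine Frequency Vector}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that one-dimensional Schr\"odinger operators with an analytic
two-frequency potential, in continuous or discrete time, have pure point
spectrum for almost every phase wherever the Lyapunov exponent is positive.
This holds for every analytic potential and every Diophantine frequency
vector. The eigenfunctions decay faster than $\exp(-|t|^a)$ for all $a<1$.
\end{abstract}

\tableofcontents

\section{Introduction}

This paper is about the operators on $L^2(\R)$
\begin{equation}\label{eq:cont}
 [H(\theta)y](t)=-y''(t)+V(t,\theta+t\omega)y(t)
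\end{equation}
and their counterparts on $\ell^2(\Z)$,
\begin{equation}\label{eq:disc}
 [H(\theta)y](t)=-y(t+1)-y(t-1)+V(\theta+t\omega)y(t).
\end{equation}
Here $V$ is real analytic on $\T\times\T^d$, respectively $\T^d$, with
$\T=\R/\Z$, and $\theta\in\T^d$. The frequency vector $\omega$ is fixed. We
assume only that, for some $c,A>0$,
\begin{equation}\label{eq:DC}
 \dist(k\cdot\omega,\Z)\ge c|k|^{-A},\qquad k\in\Z^d\setminus\{0\}.
\end{equation}
Let $L(E)$ be the Lyapunov exponent. We prove the following.

\begin{theorem}\label{thm:main}
Let $d\le2$, let $V$ be any real analytic potential, and let $\omega$ satisfy
\eqref{eq:DC}. Then for almost every $\theta\in\T^d$ the operator
\eqref{eq:cont}, or \eqref{eq:disc}, has pure point spectrum in
$\{E:L(E)>0\}$. Every eigenfunction with eigenvalue in this set is
$O(\exp(-|t|^a))$ for all $a<1$.
\end{theorem}

That positivity of $L$ implies localization was shown by Bourgain and
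Goldstein \cite{BG00} for \eqref{eq:disc}, and by Binder, Kinzebulatov and
Voda \cite{BKV17} for \eqref{eq:cont}. Both theorems discard a null set of
Diophantine frequencies. This set depends on $V$ and has no arithmetic
description, so the theorems give no information about a prescribed vector
such as $(\sqrt2,\sqrt3)$. The finer multifrequency analysis of Goldstein,
Schlag and Voda \cite{GSV16} also removes frequencies.

The expectation that no Diophantine frequency needs to be removed goes back to
Jitomirskaya's work \cite{Jit99} on the almost Mathieu operator. For $d=1$ it
was confirmed at large coupling by Sinai \cite{Sin87} and by Fr\"ohlich,
Spencer and Wittwer \cite{FSW90} for cosine-like potentials. For general
analytic potentials at large coupling Eliasson \cite{Eli97} obtained pure point
spectrum, and exponential decay was proved in \cite{CSZ26,LWYZ26}. Very
recently Ge and Jitomirskaya \cite{GJ26} settled the one-frequency problem for
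\eqref{eq:disc} in the whole region $L>0$. In all these results the phase is
one-dimensional, so that an energy is resonant near only finitely many phases.
The proof in \cite{GJ26} rests on the quantization of the acceleration and on a
finite-dimensional dual cocycle, and neither is available for $d=2$. As far as
we know, Theorem~\ref{thm:main} is the first non-perturbative result for
general analytic potentials at a prescribed frequency vector with more than one
phase variable.

The theorem falls short of the expected statement in two respects: we do not
reach $a=1$, and for $d\ge3$ our result is conditional. To state it, call a
pair $P=(\theta,E)$ with $L(E)>0$ a \emph{state}, and let $\mu$ be the spectral
measure of $H(\theta)$ integrated over $\theta$. In Section~\ref{sec:jets} we
attach to $\mu$-almost every state a formal power series in the phase, the
limit of the Taylor series of the finite interval eigenvalues that approximate
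$E$. Let $W(P)\subset\R^d$ be the space of directions in which this series is
constant.

\begin{theorem}\label{thm:general}
Let $d$ be arbitrary. For $\mu$-almost every state, $W(P)\ne\R^d$. For
$\mu$-almost every state with $\dim W(P)\le1$, every polynomially bounded
solution of $H(\theta)y=Ey$ is $O(\exp(-|t|^a))$ for all $a<1$.
\end{theorem}

With $\omega$ fixed, a double resonance could occur on an open set of phases:
two eigenvalue branches that live far apart could nearly coincide. We do not
rule this out. We show instead that it is harmless, in two stages. First we
push $\mu$ forward to a space of jets and prove that the image is a rectifiable
measure. It follows that only boundedly many branches resonate with a typical
state, and that they are translates of one another in the phase. In particular
the size of their splitting stays the same as the phase moves. Then we move the
phase until other eigenvalues, living between the resonant sites, cross the
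resonant energy. There the tunneling amplitude is much larger than before. But
the splitting is always at least the tunneling amplitude. So at the original
phase tunneling was too weak to mix the two sites.

The large deviations estimate, the Avalanche Principle and the study of finite
interval eigenvalue branches come from \cite{BG00,GS01,GS08}, and from
\cite{BKV17} in continuous time. The level repulsion lemma is from
\cite{FSW90}. Parallel branches are also the main difficulty in \cite{GJ26},
and there too one moves until a third branch arrives. That argument follows the
real branches through the crossing, where for $d=1$ only boundedly many
branches meet. We have no such bound, and we go around the crossings in the
complex domain.

Section~\ref{sec:transfer} collects the facts we need about transfer matrices,
and Section~\ref{sec:jets} constructs the jets. The first stage occupies
Sections~\ref{sec:count} and~\ref{sec:translates}, and the second
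Sections~\ref{sec:continuation} and~\ref{sec:tunneling}. The theorems are
deduced in Section~\ref{sec:proof}. We write the proofs for \eqref{eq:cont};
the changes of notation for \eqref{eq:disc} are in the Appendix.

\section{Transfer Matrices and Resonances}\label{sec:transfer}

For a solution of $H(\theta)y=Ey$ we write $Y=(y,y')$. The transfer matrix of
$I=[a,b]$, which sends $Y(a)$ to $Y(b)$, is
\[
 M_I(\theta,E)=\begin{bmatrix}u_a(b)&v_a(b)\\u_a'(b)&v_a'(b)\end{bmatrix}.
\]
The zeros in $E$ of $f_I:=v_a(b)$ are the eigenvalues of the Dirichlet
restriction $H_I(\theta)$. Their imaginary parts are at most $C|\Im\theta|$.
For real $\theta$ they are simple, and a bounded set contains $O(|I|)$ of them.
Shifting $I$ by $x\in\Z$ is the same as shifting $\theta$ by $x\omega$. We use
freely that $\norm{Y(t)}$ is comparable to the $L^2$ norm of $y$ on a unit
interval near $t$, and that spectral projections onto bounded sets have bounded
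kernels. All lengths and scales are assumed large, and $B(\theta,r)$ denotes a
polydisk in $\C^d$.

By \cite[Prop.~3.2]{BKV17} the set $\{L>0\}$ is open. Fix a compact interval
$\cE$ such that $L\ge\gamma>0$ on a complex neighborhood of $\cE$. There is
$\sigma>0$ such that, for energies in this neighborhood,
\begin{gather}
 \mes\{\theta\in\T^d:\log\norm{M_I(\theta,E)}<|I|L(E)-|I|^{1-\sigma}\}
   \le\exp(-|I|^{3\sigma}),\label{eq:ldt}\\
 \log\norm{M_I(\theta,E)}\le|I|\bigl(L(E)+C|\Im\theta|\bigr)+|I|^{1-\sigma},
   \qquad|\Im\theta|\le c,\label{eq:ub}\\
 |L(E)-L(E')|\le C\exp\bigl(-\bigl|\log|E-E'|\bigr|^{\sigma}\bigr).
   \label{eq:holder}
\end{gather}
These follow, respectively, from Theorem~3.1, from Corollary~3.12 and the three
lines theorem, and from Proposition~3.2 and Corollary~3.10 of \cite{BKV17}.

Let $\cN$ be the integrated density of states and $n_I(\theta,E)$ the number of
eigenvalues of $H_I(\theta)$ below $E$. After decreasing $\sigma$ we have, for
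all real $\theta$,
\begin{equation}\label{eq:ids}
 \cN(E-|I|^{-\sigma})-|I|^{-\sigma}\le n_I(\theta,E)/|I|
 \le\cN(E+|I|^{-\sigma})+|I|^{-\sigma}.
\end{equation}
Indeed, $n_I$ is additive up to an error of one per cut, so
$n_I=\ell^{-1}\sum_{x\in I\cap\Z}n_{[0,\ell]}(\theta+x\omega,E)+O(\ell+|I|/\ell)$.
A change of the phase by $1/\ell$ moves eigenvalues by at most $C/\ell$. If
$\ell$ is a small power of $|I|$, the orbit visits all cubes of side $1/\ell$
equally often, up to a relative error $1/\ell$.

\begin{definition}
The \emph{defect} of $I$ is
$\Delta_I(\theta,E)=|I|L(E)-\log\norm{M_I(\theta,E)}$. A site $x\in\Z$ is
\emph{$\ell$-singular} if $\Delta_{[x-\ell,x+\ell]}>\gamma\ell/8$. The energy
$E$ is \emph{$\eta$-resonant in $I$} if there is $y\in H^2(\R)$ supported in
$I$ with $\norm y=1$ and $\norm{(H(\theta)-E)y}\le\eta$.
\end{definition}

\begin{lemma}\label{lem:basic}
Let $\theta$ be real and $E$ a complex energy near $\cE$.
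\begin{enumerate}
\item[(a)] If $\Delta_I\ge2|I|^{1-\sigma}$, then $E$ is
$\exp(-|I|^\sigma)$-resonant in $I$. In particular
$|\Im E|\le\exp(-|I|^\sigma)$.
\item[(b)] If $x$ is not $\ell$-singular, then every solution satisfies
$\norm{Y(t)}\le e^{-\gamma\ell/4}\max_\pm\norm{Y(x\pm\ell)}$ for
$|t-x|\le\ell/2$.
\item[(c)] If $E$ is $e^{-C\ell}$-resonant in $I$ and $\ell\ge\log|I|$, then
there is an $\ell$-singular site within distance $1$ of $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $t\in I=[a,b]$ write $A=M_{[a,t]}$ and $B=M_{[t,b]}$.

(a) By \eqref{eq:ldt} there is a phase within $\exp(-|I|^{2\sigma})$ of
$\theta$ at which $\log\norm{M_I}$ is larger by at least $1$. So at some phase
in between $\norm{\nabla_\theta M_I}\ge c\exp(|I|^{2\sigma})\norm{M_I}$. At that
phase Duhamel's formula gives a $t$ with $\norm{BA}\le\eta\norm A\norm B$, where
$\eta=C|I|\exp(-|I|^{2\sigma})$. Since $\norm A\le\norm B\norm{BA}$ we get
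$\norm B\ge\eta^{-1/2}$, and likewise $\norm A\ge\eta^{-1/2}$. Let $Z_-,Z_+$ be
unit vectors that are most contracted by $A^{-1}$ and by $B$. Then
$\norm{BA}\ge\norm A\norm B|\det(Z_-,Z_+)|$, so we may assume
$Z_-=Z_++O(\eta)$. Glue the solution on $[a,t]$ with $Y(t)=Z_-$ to the solution
on $[t,b]$ with $Y(t)=Z_+$, and extend by zero. The result has norm at least
$c$, and its jumps at $a,t,b$ are $O(\eta^{1/2})$. Removing the jumps and
returning to the phase $\theta$ gives the claim.

(b) Take $I=[x-\ell,x+\ell]$. The identity $\det(p,q)Y=\det(Y,q)p+\det(p,Y)q$,
with $p$ and $q$ the images of unit vectors under $B^{-1}$ and $A$, gives
\[
 \norm{BA}\norm{Y(t)}\le\norm B\norm{Y(a)}+\norm A\norm{Y(b)}.
\]
Now bound $\norm A$ and $\norm B$ by \eqref{eq:ub}.

(c) The maximum of $\norm Y$ for the resonant function is at least
$|I|^{-1/2}$. Let $x$ be an integer nearest to a point of maximum. On
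$[x-\ell,x+\ell]$ the function is much closer than $|I|^{-1/2}$ to a solution,
so the conclusion of (b) fails at $x$.
\end{proof}

\begin{lemma}[cf.\ \cite{FSW90}]\label{lem:repulsion}
Suppose two orthonormal eigenfunctions of $H_I(\theta)$, with eigenvalues
$E,E'$ in a fixed bounded set, each have at least $3/4$ of their mass in an
interval $J$. Then $|E-E'|\ge e^{-C|J|}$.
\end{lemma}

\begin{proof}
Their Wronskian is everywhere at most $|E-E'|$. So on $J$ they are proportional
up to an error $e^{C|J|}|E-E'|$. If this error were small, they could not be
orthogonal.
\end{proof}

\section{Eigenvalue Branches and Their Jets}\label{sec:jets}

Fix a \emph{grid} $k^{-1}\Z$ so fine that $v_a$ and $v_{a'}$ are uniformly
independent when $a,a'$ are adjacent grid points. A grid interval is one with
endpoints in the grid.

\begin{definition}
A real phase $\theta$ is \emph{$(n,r)$-regular} if the following hold. For each
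grid interval $I\subset[-n,n]$, each eigenvalue of $H_I(\theta)$ within distance
$1$ of $\cE$ extends to a holomorphic eigenvalue on $B(\theta,r)$, called a
\emph{branch}. Moreover, $|g+ie^{-n^2}|$ varies by at most a factor $2$ on
$B(\theta,r)$ whenever
\[
 g=\lambda-\lambda'\qquad\text{or}\qquad g=F(\cdot,\lambda(\cdot)).
\]
Here $\lambda,\lambda'$ are branches, possibly for different intervals, and $F$
is an entry of $M_J$ or an integral $\int_Jv_a^2$, with $J$ a grid interval and
$a$ a grid point in $[-n,n]$.
\end{definition}

Thus at a regular phase every resonance persists on a whole polydisk. Since
$|\Im\lambda|\le Cr$, a branch satisfies
$|\partial^\alpha\lambda|\le C_\alpha r^{1-|\alpha|}$ on $B(\theta,r/2)$ for
$|\alpha|\ge1$.

\begin{lemma}\label{lem:regular}
The phases that are not $(n,r)$-regular have measure at most $n^Cr$.
\end{lemma}

\begin{proof}
Cover $\T^d$ by polydisks of radius $n^{-10}$. For each of them choose a bounded
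$E^+>\max\cE+2$ at distance at least $n^{-4}$ from all the spectra at the
center. On a polydisk ten times larger, the symmetric functions of the
eigenvalues of $H_I$ with real part below $E^+$ are holomorphic. Let $\Phi$ be
the product of the discriminants of these sets of eigenvalues and of all the
factors $g+ie^{-n^2}$ formed with them. Then $\Phi$ is holomorphic and
$|\Phi|\le\exp(n^C)$. By Lemma~\ref{lem:repulsion}, $|\Phi|\ge\exp(-n^C)$ at real
points. A Taylor polynomial $Q$ of degree $k\le n^C$ approximates $\Phi$ with a
much smaller error.

For a polynomial $Q_1$ of degree at most $k$, the set of real points where
$|\partial_iQ_1|>|Q_1|/r'$ meets each line in the direction $i$ in measure at
most $2k^2r'$. Apply this to all derivatives of $Q$. Outside a set of measure
$n^Cr'$ we get $|\partial^\alpha Q(\theta)|\le r'^{-|\alpha|}|Q(\theta)|$ for all
$\alpha$, and then $\Phi$ has no zeros in $B(\theta,cr')$. On this polydisk the
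eigenvalues are simple, hence holomorphic. Each $\log|g+ie^{-n^2}|$ is
pluriharmonic there, at most $Cn$, and at least $-n^2$ at $\theta$. Take
$r'=n^4r$ and apply Harnack's inequality.
\end{proof}

Let $\mu_\theta(\Omega)=\tr(1_{[0,1]}1_\Omega(H(\theta))1_{[0,1]})$ and let
$d\mu=d\mu_\theta(E)\,d\theta$ on $\T^d\times\cE$. Its projection to $\cE$ is
$d\cN$. If $E$ is $\eta$-resonant in $k$ disjoint subintervals of an integer
interval $I$, then the spectral theorem gives
\begin{equation}\label{eq:mass}
 \sum_{x\in I\cap\Z}\mu_{\theta+x\omega}([E-2\eta,E+2\eta])\ge3k/4.
\end{equation}

In the rest of this section $n$ is a power of $2$, and
\[
 r_n=\exp(-\log^2n),\qquad\rho_n=\exp(-\log^3n).
\]
Almost every phase is $(n,r_n)$-regular for all large $n$. Let $X_n$ be the set
of states such that, for all dyadic $n'\ge n$, the phase is
$(n',\rho_{n'})$-regular and $0$ is $n'$-singular. By the eigenfunction
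expansion \cite[Sec.~C.5]{Sim82} and Lemma~\ref{lem:basic}(b), the set $\Omega$
of energies in $\cE$ for which $0$ is not $n$-singular has
$\mu_\theta(\Omega)\le Ce^{-\gamma n/2}\sum_\pm\mu_{\theta\pm n\omega}(\Omega)$.
So the complement of $X_n$ has $\mu$-measure at most $\rho_n^{1/2}$.

For $P=(\theta,E)\in X_n$ let $\lambda^{(n)}$ be a branch for $[-n,n]$ closest to
$E$ at $\theta$. By Lemma~\ref{lem:basic}(a),
$|\lambda^{(n)}(\theta)-E|\le e^{-n^\sigma}$. By regularity
$|\lambda^{(n)}-\lambda^{(2n)}|\le Ce^{-n^\sigma}$ on $B(\theta,\rho_{2n})$. So the
Taylor coefficients at $\theta$ converge to limits $a_\alpha(P)$, and
\begin{equation}\label{eq:jetconv}
 |\partial^\alpha\lambda^{(n)}(\theta)/\alpha!-a_\alpha(P)|\le e^{-n^\sigma/2},
 \qquad|\alpha|\le n^{\sigma/2}.
\end{equation}
Put $\jet^q(P)=(a_\alpha(P))_{|\alpha|\le q}$, and let $\jet^q\lambda(\theta)$ be
the $q$-jet of a function $\lambda$. For a $q$-jet $\jet$, let $\cD\jet$ be the
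linear map $v\mapsto\partial_v\jet$ from $\R^d$ to the $(q-1)$-jets. Then
\[
 W(P)=\bigcap_q\ker\cD\jet^q(P).
\]
For almost every state, large $n$ and unit $v\in W(P)$, Taylor expansion to
order $n^{\sigma/2}$ and \eqref{eq:jetconv} give
\begin{equation}\label{eq:flat}
 |\partial_v\lambda^{(n)}|\le\exp(-n^{\sigma/3})\quad\text{on }B(\theta,r_n/2).
\end{equation}

The next lemma says that most states lying near an analytic graph have nearly
the jets of that graph.

\begin{lemma}\label{lem:match}
Fix $q$ and $\kappa>0$, and let $n^\kappa\le h\le n^\sigma$. Let $\lambda$ be
holomorphic and bounded by $C$ on the complex $\rho_n$-neighborhood of a set
$A\subset\R^d$ of diameter at most $C$. Then the states with $\theta\in A$,
\[
 |E-\lambda(\theta)|\le2e^{-h}\quad\text{and}\quad
 |\jet^q(\theta,E)-\jet^q\lambda(\theta)|>e^{-c_qh}
\]
have $\mu$-measure $O(\rho_n^{1/2})$.
\end{lemma}

\begin{proof}
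Discard the states outside $X_n$. There remain at most $\rho_n^{-C}$ pairs
consisting of a cube of side $\rho_n/4$ and a branch $\lambda^{(n)}$. On each,
$g=\lambda^{(n)}-\lambda$ has derivatives of order at most $q+1$ bounded by
$\rho_n^{-C}$. The set where $|g|\le\eta$ and $|\partial_ig|\ge\eta^{1/3}$ has
measure at most $\rho_n^{-C}\eta^{1/3}$: cut the lines in the direction $i$ into
pieces on which $\partial_ig$ varies by at most $\eta^{1/3}/2$, and note that each
piece contributes at most $4\eta^{2/3}$. Start with $\eta=3e^{-h}$, repeat for
the derivatives of $g$, and use \eqref{eq:jetconv}.
\end{proof}

\begin{proposition}\label{prop:ac}
Let $\xi$ be a linear map from the $q$-jets to $\R^k$. Restrict $\mu$ to the
states for which $\xi\circ\cD\jet^{q+1}(P)$ is onto. The image of this measure
under $\xi\circ\jet^q$ is absolutely continuous.
\end{proposition}

\begin{proof}
Let $\chi\ge0$ be a smooth function of the $(q+1)$-jet, compactly supported
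where $\xi\circ\cD\jet$ is onto and the constant term is interior to $\cE$. It
suffices to treat the image $\nu_\infty$ of $\chi(\jet^{q+1})\mu$. Let
$\vartheta$ be a cutoff equal to $1$ at the $(n,\rho_n)$-regular phases and
supported within $\rho_n/4$ of them. Put
\[
 \nu_n=\sum_\lambda(\xi\jet^q\lambda)_*
 \bigl(\chi(\jet^{q+1}\lambda)\,w_\lambda\,\vartheta\,d\theta\bigr),
\]
where $\lambda$ runs over the eigenvalues of $H_{[-n,n]}$ and $w_\lambda$ is the
mass in $[0,1]$ of the normalized eigenfunction. The weight $w_\lambda$ is a
quotient of two integrals $\int v_{-n}^2$. By regularity it is bounded on complex
polydisks of radius $\rho_n$, so its gradient is at most $C/\rho_n$. Lift the
coordinate vector fields of $\R^k$ through $\xi\jet^q\lambda$ and integrate by
parts. This gives
\begin{equation}\label{eq:bv}
 \Bigl|\int\nabla\varphi\,d\nu_n\Bigr|\le\rho_n^{-C}\norm\varphi_\infty .
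\end{equation}

To compare $\nu_n$ with $\nu_\infty$, let $\theta$ be regular and
$\eta=\exp(-n^{\sigma/2})$. At an energy $E+i\eta$ with $E\in\cE$, the difference
of the Green's functions of $H$ and $H_{[-n,n]}$ is a solution on $[-n,n]$
bounded by $C/\eta$. By Lemma~\ref{lem:basic}(a),(b) it is $O(e^{-cn})$ on
$[0,1]$. So $\mu_\theta$ and $\mu^n_\theta=\sum w_\lambda\delta_\lambda$ have the
same Poisson integrals at height $\eta$ over $\cE$, up to $O(e^{-cn})$.

Let $\Omega$ run over the components of the $\eta^{1/2}$-neighborhood of the
spectrum of $H_{[-n,n]}$ that lie in a fixed compact subset of the interior of
$\cE$. Integrating the Poisson integrals over $\Omega$ gives
\[
 \sum_\Omega|\mu_\theta(\Omega)-\mu_\theta^n(\Omega)|
 \le Cn\eta^{1/2}+2\mu_\theta\{E\in\cE:(\theta,E)\notin X_n\}.
\]
By regularity and \eqref{eq:jetconv}, all branches and all states of $X_n$ with
energy in one $\Omega$ have the same $(q+1)$-jet up to $\eta^{1/3}$. Therefore
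\[
 \Bigl|\int\varphi\,d\nu_\infty-\int\varphi\,d\nu_n\Bigr|
 \le C\rho_n^{1/2}\norm\varphi_\infty+C\eta^{1/3}\norm{\nabla\varphi}_\infty .
\]
Let $\tilde\nu_n$ be the mollification of $\nu_\infty$ at scale
$\exp(-n^{\sigma/4})$. By the last inequality and \eqref{eq:bv}, both
$\tilde\nu_n$ and $\tilde\nu_{2n}$ are within $C\rho_n^{1/2}$ of $\nu_n$ in total
variation. So $\tilde\nu_n$ converges in $L^1$.
\end{proof}

\begin{corollary}\label{cor:typical}
For almost every state, $W(P)\ne\R^d$ and the gradient $\cD\jet^1(P)$ is not
zero. Moreover $0<\cN'(E)<\infty$, and for complex $E'$ near $E$
\begin{equation}\label{eq:loglip}
 L(E')\le L(E)+C(E)|E'-E|\log(1/|E'-E|).
\end{equation}
\end{corollary}

\begin{proof}
Suppose $W(P)=\R^d$ and take a dyadic $\ell\simeq n^{\sigma/4}$. The site $0$ is
$\ell$-singular. By regularity and \eqref{eq:flat},
$\Delta_{[-\ell,\ell]}(\theta',E)\ge\gamma\ell/9$ for all real
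$\theta'\in B(\theta,r_n/2)$. This contradicts \eqref{eq:ldt}.

By Proposition~\ref{prop:ac} with $\xi=a_\alpha$, the states at which
$a_\alpha=0$ while some $a_{\alpha+e_i}\ne0$ form a null set. So almost
everywhere a vanishing gradient forces $W(P)=\R^d$. Now $\xi=a_0$ shows that
$d\cN$ is absolutely continuous on $\cE$, which gives the claim about $\cN'$.
Finally, for Lebesgue almost every $E\in\R$ the Riesz measure of the subharmonic
function $L$ gives mass $O(r)$ to the disk of radius $r$ about $E$. This implies
\eqref{eq:loglip}.
\end{proof}

\section{Counting Resonances}\label{sec:count}

Each resonance contributes a definite amount of spectral measure near the jet of
$P$, and Proposition~\ref{prop:ac} limits the total. When $W(P)$ is a line we
need to know that the resonance extends a long way along it.

\begin{lemma}\label{lem:line}
Let $T\ge1$, let $|I|=\ell$ be large depending on $T$, and let $v\in\R^d$ be a
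unit vector. Suppose $\theta$ is real, $E\in\cE$, and
$\Delta_I(\theta+\tau v,E)\ge\gamma\ell/20$ for $|\tau|\le\exp(-\log^3\ell)$. Let
$\cM(\tau)$ be the largest number of disjoint subintervals of $I$ in which $E$ is
$\exp(-\ell^{\sigma/2})$-resonant at the phase $\theta+\tau v$. Then
$\int_{-2T}^{2T}\cM\,d\tau\ge T$.
\end{lemma}

\begin{proof}
Assume the integral is less than $T$. Call $J\subset I$ \emph{strong} at $\tau$
if $\Delta_J(\theta+\tau v,E)\ge\gamma|J|/20$. Let $b_0=b_0(T)$ be large,
$b_0\le b\le\log^3\ell$, and $\varrho=c_1/b$ with $c_1$ small. Suppose that
$|J|\ge\ell^{2/3}$, that $\tau_0\in[0,T]$, and that $J$ is strong on a subset of
$[\tau_0-\varrho/4,\tau_0+\varrho/4]$ of measure at least $e^{-b}$.

In the disk of radius $\varrho$ about $\tau_0$, this subset has harmonic measure
at least $c/b$ as seen from $|\tau-\tau_0|\le\varrho/2$. By \eqref{eq:ub} and the
two constants theorem,
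\[
 \Delta_J(\theta+\tau v,E)\ge c|J|/b,\qquad|\tau-\tau_0|\le\varrho/2.
\]
In particular $\cM\ge1$ on this interval, by Lemma~\ref{lem:basic}(a).

Cut $J$ into $k\simeq b^3$ equal pieces, and consider the unions $J'$ of two
adjacent pieces. If no $J'$ is strong at $\tau$, then the Avalanche Principle
\cite[Prop.~2.2]{GS01} applies, and together with \eqref{eq:ub} it gives
$\Delta_J\le\sum\Delta_{J'}+O(k|J|^{1-\sigma})$. Each term is at most $C|J|/k$.
So at least $cb^2$ of the $J'$ have defect above $2|J'|^{1-\sigma}$, and
$\cM(\tau)\ge cb^2$. By our assumption this happens on a set of measure at most
$CT/b^2\le\varrho/8$. Hence some $J'$ is strong on a subset of
$[\tau_0+\varrho/4,\tau_0+\varrho/2]$ of measure at least $c/b^4$.

We can therefore repeat the step with $J'$, with $\tau_0+3\varrho/8$, and with
$\max(5\log b,b_0)$ in place of $b$. Start from $J=I$, $\tau_0=0$ and
$b=\log^3\ell$. By the time $b$ reaches $b_0$, the length of $J$ has dropped by a
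factor at most $\log^{10}\ell$. After $C(T)$ further steps we have shown that
$\cM\ge1$ on $[0,T]$, a contradiction.
\end{proof}

From now on we consider only states with $w:=\dim W(P)\le1$. We write $W=W(P)$
and $d'=d-w$, and we let $q$ be the least integer with $W=\ker\cD\jet^q(P)$.
Constants may depend on $P$. For a power of two $N$ we put
\[
 n=4N,\qquad r=r_n^{q+2}.
\]
On $B(\theta,Cr)$ we then have $\jet^{q+1}\lambda^{(n)}=\jet^{q+1}(P)+o(1)$ and
$\jet^q\lambda^{(n)}=\jet^q(P)+O(r)$.

\begin{proposition}\label{prop:count}
For almost every such state the following hold.
\begin{enumerate}
\item[(a)] There is $D_*$ such that for every $\kappa>0$, all large $N$ and all
dyadic $\ell\in[N^\kappa,N^{\sigma/4}]$, the interval $[-3N,3N]$ contains at most
$D_*$ $\ell$-singular sites with mutual distances above $2\ell$.
\item[(b)] There are a compact set $\Sigma$ of $q$-jets and a linear map $\xi$ to
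$\R^{d'}$, taken from a countable family independent of $P$, such that
$\xi\circ\cD\jet^{q+1}(P)$ is onto, $|\jet-\jet'|\le C|\xi\jet-\xi\jet'|$ on
$\Sigma$, and
\[
 \dist(\jet^q\lambda^{(n)}(\theta'),\Sigma)\le\exp(-N^{\sigma^2/10})
\]
for all but a fraction $o(1)$ of the real points $\theta'\in B(\theta,r)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $q$ and $w$, and let $\nu=\jet^q_*\mu$. Let $O$ be the open set of $q$-jets
whose constant term is interior to $\cE$ and for which $\cD\jet$ has rank at least
$d'$. Apply Proposition~\ref{prop:ac} to a countable dense set of projections. It
shows that
\begin{equation}\label{eq:proj}
 \text{a subset of $O$ is $\nu$-null if almost all its projections to
 $\R^{d'}$ are Lebesgue null.}
\end{equation}
The points where $\nu$ has infinite upper $d'$-density form a set of zero
$d'$-dimensional Hausdorff measure \cite[Thm.~6.9]{Mat95}. So for almost every
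$P$,
\begin{equation}\label{eq:density}
 \nu\{\jet:|\jet-\jet^q(P)|\le Cr\}\le C(P)r^{d'}.
\end{equation}

Let $x_1,\dots,x_D$ be singular sites as in (a). Let $A$ be a measurable set of
real points of $(\theta+W^\perp)\cap B(\theta,dr)$. For $\theta'\in A$ and
$v\in W$ put $\lambda(\theta'+v)=\lambda^{(n)}(\theta')$. By regularity and
\eqref{eq:flat}, each interval $I_j=[x_j-\ell,x_j+\ell]$ has defect at least
$\gamma|I_j|/20$ at $(\theta'+v,\lambda(\theta'))$ for $|v|\le r$. Let
$A_T=A+\{v\in W:|v|\le2T\}$. Use Lemma~\ref{lem:line} if $w=1$ and
Lemma~\ref{lem:basic}(a) if $w=0$, and then \eqref{eq:mass}. We obtain
\[
 \sum_j\sum_{x\in I_j\cap\Z}\int_{A_T}
 \mu_{\theta'+x\omega}\bigl\{E':|E'-\lambda(\theta')|\le2e^{-\ell^{\sigma/2}}\bigr\}
 \,d\theta'\ge\tfrac34DT^w\mes_{d'}A.
\]
Apply Lemma~\ref{lem:match} to each function $\lambda(\cdot-x\omega)$. Apart from
a total mass $o(r^d)$, the states counted above have jets in the
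$\exp(-c\ell^{\sigma/2})$-neighborhood $Z_A$ of $\jet^q\lambda^{(n)}(A)$.

Call $(k,l)\in\Z\times\Z^d$ an \emph{$N$-relation} if it is not zero and
\[
 |k|\le7N,\qquad|k\omega+l|\le5T,\qquad\dist(k\omega+l,W)\le Cr,
\]
and let $\mathsf r_N$ be the number of $N$-relations. No state is counted more
than $1+\mathsf r_N$ times, so
\begin{equation}\label{eq:area}
 \tfrac34DT^w\mes_{d'}A\le(1+\mathsf r_N)\,\nu(Z_A)+o(r^d).
\end{equation}

We claim that $\mathsf r_N$ is bounded for a suitable fixed $T$. If $w=0$ it is
zero, by \eqref{eq:DC}. Let $w=1$. Take $D=1$, $x_1=0$, and $A$ as large as
possible. If $T$ is large, \eqref{eq:density} and \eqref{eq:area} show that there
is an $N$-relation for every large $N$. Let $(k,l)$ be an $N$-relation and
$(k',l')$ a $2N$-relation. The $2\times2$ minors of the pair $k\omega+l$,
$k'\omega+l'$ are $O(r)$, and they equal
\[
 (kl_j'-k'l_j)\omega_i-(kl_i'-k'l_i)\omega_j+(l_il_j'-l_jl_i').
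\]
The coefficients are integers of size $O(N^2)$, so by \eqref{eq:DC} they vanish.
Thus all relations, for all large $N$, are multiples of one primitive vector. The
condition $|k\omega+l|\le5T$ now bounds their number.

Part (a) follows from \eqref{eq:density} and \eqref{eq:area}. It also follows
from \eqref{eq:area} that $\nu$ has positive upper $d'$-density at $\jet^q(P)$.
The points of positive upper density form a set of $\sigma$-finite
$d'$-dimensional Hausdorff measure. By the Besicovitch--Federer theorem
\cite[Thm.~18.1]{Mat95}, almost all projections of its purely unrectifiable part
are null. In view of \eqref{eq:proj}, $\jet^q(P)$ lies almost surely on one of
countably many $C^1$ submanifolds of dimension $d'$. Choose a rational $\xi$ that
is injective on the tangent space at $\jet^q(P)$ and makes
$\xi\circ\cD\jet^{q+1}(P)$ onto. Let $\Sigma\subset O$ be the part of the
submanifold in a small closed rational ball containing $\jet^q(P)$.

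By the density theorem for Radon measures \cite[Cor.~2.14]{Mat95} and
\eqref{eq:density}, $\nu(Z_A\setminus\Sigma)=o(r^{d'})$ for almost every $P$.
Apply \eqref{eq:area} with $D=1$, $\ell\simeq N^{\sigma/4}$, and $A$ the set of
points whose jets are farther than $\frac12\exp(-N^{\sigma^2/10})$ from $\Sigma$.
We get $\mes_{d'}A=o(r^{d'})$. Together with \eqref{eq:flat} this proves (b).
\end{proof}

\begin{remark}
The bound on $\mathsf r_N$ is the reason for assuming $\dim W\le1$. A subspace of
dimension two can have approximate relations at every scale and no exact one.
\end{remark}

Part (a) lets us turn averaged statements about the eigenvalues of a box into
statements about a typical state. Fix a small $\eps>0$. From now on $N$ runs over
the sequence
\begin{equation}\label{eq:seq}
 2^{\lfloor(1+2\eps)^j\rfloor},\qquad j\ge1.
\end{equation}
An \emph{$N$-box at $x\in\Z$} is a grid interval with endpoints in $[-x,1-x)$ and
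$[N-x,N+1-x)$. A property holds \emph{for most $N$-boxes} if it holds for all
$N$-boxes at all but $o(N)$ of the integers $x\in[0,N]$.

\begin{lemma}\label{lem:transport}
Let $\cB(\theta,\Lambda)\subset\R$ be finite sets, defined for all $N$-boxes
$\Lambda$, such that $\cB(\theta+\omega,\Lambda)=\cB(\theta,\Lambda+1)$ and
\[
 \sum_NN^{-1}\max_\Lambda\int\#\cB(\theta,\Lambda)\,d\theta<\infty.
\]
Then for almost every state and every $\kappa>0$ we have
$\dist(E,\cB(\theta,\Lambda))>\exp(-N^\kappa)$ for most $N$-boxes.
\end{lemma}

\begin{proof}
We may assume that $\kappa$ is small. Let $\eta=\exp(-N^\kappa)$, take a dyadic
$\ell\simeq N^{\kappa/2}$, and let $\Pi$ be the spectral projection of
$H(\theta)$ onto $[E-2\eta,E+2\eta]$. On an interval $J$ of length $O(\ell)$, a
unit vector in the range of $\Pi$ is uniformly within $\eta^{1/2}$ of the solution
with the same Cauchy data. So $\Pi(t,t)\le e^{-c\ell}$ near sites that are not
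$\ell$-singular. Also $1_J\Pi$ is close in Hilbert--Schmidt norm to an operator of
rank two, so $\tr(1_J\Pi)\le3$. By Proposition~\ref{prop:count}(a), for almost
every state there is $T$ such that for all $N$
\[
 \sum_{|x|\le N}\mu_{\theta+x\omega}([E-2\eta,E+2\eta])\le T.
\]
Let $X$ be the set of states with a given $T$. For any $\theta'$ and $b\in\R$, the
states $(\theta'+x\omega,E)\in X$ with $0\le x\le N$ and $|E-b|\le\eta$ have total
mass at most $T$; apply the last inequality to any one of them. So the fraction of
bad $x\in[0,N]$ has $\mu$-integral over $X$ at most
$CTN^{-1}\max_\Lambda\int\#\cB\,d\theta$. This is summable in $N$.
\end{proof}

\section{Resonant Branches are Translates}\label{sec:translates}

Two branches that lie on the same rectifiable set of jets can only differ by a
translation. Here is the quantitative version.

\begin{proposition}\label{prop:translate}
Let $0<\kappa<\sigma^2/10$ and $h=N^{1-\eps/3}$. For almost every state and most
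$N$-boxes $\Lambda$ the following holds. Let $\lambda_1,\dots,\lambda_D$ be
branches for $\Lambda$. Suppose that at $\theta$ they are within $\exp(-N^\kappa)$
of $E$ and at least $\exp(-N^{1-\eps/2})$ apart, and that the derivatives of their
normalized eigenfunctions at the ends of $\Lambda$ are at most
$\exp(-N^{1-\eps/5})$. Then there are $p_1=0,p_2,\dots,p_D\in\R^d$ such that
\begin{gather}
 |\lambda_i-\lambda_1(\cdot+p_i)|\le e^{-ch}\quad\text{on }B(\theta,r/2),
 \label{eq:translate}\\
 r|p_i-p_j|\le|\lambda_i(\theta)-\lambda_j(\theta)|\le C|p_i-p_j|.
 \label{eq:psize}
\end{gather}
\end{proposition}

\begin{proof}
Fix $(\Sigma,\xi)$ from Proposition~\ref{prop:count}(b). Let $\cA(\theta,\Lambda)$
be the set of eigenvalues $\lambda$ of $H_\Lambda(\theta)$ whose eigenfunctions
have boundary derivatives at most $\exp(-N^{1-\eps/4})$ and for which
\[
 e^{-h}\le\dist(\jet^q\lambda(\theta),\Sigma)\le\exp(-N^{\kappa/2}).
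\]
After a cutoff at the ends of $\Lambda$, these eigenfunctions are almost
orthonormal approximate eigenfunctions of $H(\theta)$. As in \eqref{eq:mass}, the
measure $\sum_{x\in\Lambda\cap\Z}\mu_{\theta+x\omega}$ gives mass at least
$\#\cA/2$ to the $\exp(-N^{1-\eps/4}/2)$-neighborhood of $\cA$.

Discard the phases that are not $(n,r_n)$-regular. The remaining eigenvalues lie
on at most $r_n^{-C}$ branches. Apply Lemma~\ref{lem:match}, at a scale comparable
to $N^{2/\sigma}$, to their shifts by $x\omega$. This gives
\[
 N^{-1}\int\#\cA\,d\theta\le
 C\nu\bigl\{e^{-N}\le\dist(\cdot,\Sigma)\le2\exp(-N^{\kappa/2})\bigr\}+N^{-1}.
\]
Along the sequence \eqref{eq:seq} these shells have bounded overlap, so the right
side is summable.

Let $\cB(\theta,\Lambda)$ consist of the eigenvalues whose real analytic
continuation belongs to $\cA(\theta',\Lambda)$ for at least a tenth of the real
points $\theta'\in B(\theta,r)$. By Fubini's theorem $\int\#\cB\le10\int\#\cA$. By
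Lemma~\ref{lem:transport} we may assume that no $\lambda_i(\theta)$ belongs to
$\cB$. By regularity, the boundary derivatives stay small on $B(\theta,r)$, and
$|\lambda_i-\lambda^{(n)}|\le C\exp(-N^\kappa)$ on $B(\theta,r_n)$. With
Proposition~\ref{prop:count}(b) we conclude that
\begin{equation}\label{eq:onSigma}
 \dist(\jet^q\lambda_i(\theta'),\Sigma)\le e^{-h}
\end{equation}
for at least $4/5$ of the real points $\theta'\in B(\theta,r)$.

The map $\xi\circ\cD\jet^{q+1}(P)$ is invertible on $W^\perp$. By the implicit
function theorem there is a holomorphic map $\phi$ on $B(\theta,2r)$, real on real
points, such that
\[
 \xi\jet^q\lambda_1\circ\phi=\xi\jet^q\lambda_i.
\]
Moreover $\phi-\mathrm{id}$ takes values in the complexification of $W^\perp$ and
is $O(\exp(-N^\kappa/2))$. For at least half of the real points
$\theta'\in B(\theta,r)$, \eqref{eq:onSigma} holds both for $\lambda_i$ at
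$\theta'$ and for $\lambda_1$ at $\phi(\theta')$. At these points
$|\jet^q\lambda_1\circ\phi-\jet^q\lambda_i|\le Ce^{-h}$. The two constants theorem,
applied in one variable at a time, gives
\[
 \jet^q\lambda_i=\jet^q\lambda_1\circ\phi+O(e^{-ch})\quad\text{on }B(\theta,r).
\]
We can compute the derivative of $\jet^{q-1}\lambda_i$ from this relation in two
ways: by differentiating its components of order below $q$, or by applying $\cD$
to it. Comparing the two,
\[
 \cD(\jet^q\lambda_1\circ\phi)\,(D\phi-1)=O(e^{-ch})\quad\text{on }B(\theta,r/2).
\]
Since $\cD\jet^q(P)$ is injective on $W^\perp$, the map $\phi$ is a translation by
some $p_i\in W^\perp$, up to $O(e^{-ch})$. This proves \eqref{eq:translate} and the
upper bound in \eqref{eq:psize}. By the same injectivity,
$|\jet^{q-1}(\lambda_i-\lambda_j)(\theta)|\ge c|p_i-p_j|-e^{-ch}$. By regularity and
Cauchy's estimate the left side is at most
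$Cr_n^{-q}|\lambda_i(\theta)-\lambda_j(\theta)|$. This gives the lower bound.
\end{proof}

\section{Analytic Continuation of a Cluster}\label{sec:continuation}

Relation \eqref{eq:translate} holds on a polydisk of radius $r$, and we need it at
distance $N^{-\beta}$ from $\theta$. Many other eigenvalues cross ours on the way.
We go around the crossings along a Brownian path in a complex line of phases. For
the potential theory used below see \cite{Ran95}. For $0<\beta<\sigma/10$ put
\[
 \delta=N^{-\beta},\quad S=N^{1-2\beta},\quad K=N^{1-\beta/25},\quad
 K'=N^{1-\beta/50},\quad R=N^{1-\beta/100}.
\]
Thus $N^{1-\sigma}\ll S\ll\delta R\ll\delta N\ll K\ll K'\ll R$, each ratio being a
power of $N$.

We start with an averaged stability estimate. Let $\Lambda$ be an $N$-box at $0$
and $e$ a coordinate vector. Let $\cF$ be the family of functions
\[
 u(\theta,E)=\max\bigl(\log|F(\theta,E+i\exp(-s))|,\,-C_0N\bigr).
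\]
Here $C_0$ is a large constant, $s\in K\Z\cap[0,N]$, and $F$ is an entry of $M_I$
for an interval $I\subset\Lambda$ with endpoints in $K\Z\cup\partial\Lambda$. Given
an eigenvalue $\lambda\in\cE$ of $H_\Lambda(\theta)$, continue it along the phases
$\theta+ze$, where $z$ is a planar Brownian motion started at $0$. Stop when
$|z|=\delta$ or when the eigenvalue leaves a fixed bounded complex neighborhood of
$\cE$. Call $\lambda$ \emph{unstable} if, with probability above $N^{-\beta/2}$,
some $u\in\cF$ changes by $K$ along this path. For other $N$-boxes we shift the
definition.

\begin{lemma}\label{lem:stable}
The mean number of unstable eigenvalues is at most $N^{1-\beta/4}$.
\end{lemma}

\begin{proof}
Fix a circle $\theta+\R e$ and consider the curve
$\mathcal Z=\{(z,E):f_\Lambda(\theta+ze,E)=0\}$. We have $\log|f_\Lambda|\le CN$,
and $\log|f_\Lambda|\ge-CN$ when $z$ is real and $\Im E=c$. By the
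Poincar\'e--Lelong formula, $\mathcal Z$ has area $O(N)$ in a fixed complex
neighborhood of $\T\times\cE$. Add $C_0N$ to $u$, so that $u$ and $u^2$ are
nonnegative and plurisubharmonic. Integrate by parts against a cutoff, as in the
Chern--Levine--Nirenberg inequality. The Riesz measures of $u$ and $u^2$ on
$\mathcal Z$ then have masses $O(N^2)$ and $O(N^3)$.

Along the path, $u$ is the sum of a martingale and an increasing process. The
expectation of the increasing part, and that of the quadratic variation, are
bounded by the Green potentials of these two measures at the starting point. The
Green's functions of all the starting points over a real $x$ add up to at most
$\log^+(\delta/|z-x|)$, and the integral of this over $x$ is $O(\delta)$. By the
inequalities of Markov and Doob, the probability that $u$ changes by $K$, summed
over the eigenvalues and integrated over $x$, is at most
$C\delta(N^2/K+N^3/K^2)$. As $\#\cF\le C(N/K)^3$, the mean number of unstable
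eigenvalues is at most $CN^{1+\beta/2}\delta(N/K)^5\le N^{1-\beta/4}$.
\end{proof}

\subsection*{The cluster}

For the rest of the argument fix a state $P=(\theta,E)$ with $\dim W\le1$ that
avoids all the null sets above and below, for all rational values of the
parameters. Fix a polynomially bounded solution $y\ne0$, a coordinate vector $e$
with $a_e(P)\ne0$, and a rational $\beta_0<\sigma/10$. Let
\[
 \mathfrak B=\{\beta_0300^{-j}:0\le j\le4D_*^3\},
\]
and take $\eps$ much smaller than $\min\mathfrak B/D_*$. Our aim is to estimate
$y(t_0)$ when $|t_0|$ is large.

Take dyadic $\ell_0<\dots<\ell_{D_*}$ with $\ell_0\simeq|t_0|^\kappa$ and
$\ell_{j+1}\simeq\ell_j^B$. Here $B=3(D_*+11)/\sigma^2$, and $\kappa$ is so small
that $\ell_{D_*}\le|t_0|^{\eps/C}$. Consider the first $D_*+1$ terms $N$ of
\eqref{eq:seq} with $N^{1-\eps}\ge|t_0|$. By Proposition~\ref{prop:count}(a), one of
them has no $\ell_0$-singular site in the range $N^{1-\eps}/2\le|x|\le3N$. Fix this
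$N$. Then
\begin{equation}\label{eq:t0}
 N^{1-CD_*\eps}\le|t_0|\le N^{1-\eps}.
\end{equation}

By Lemma~\ref{lem:basic}(a),(c), each $\ell_{j+1}$-singular site is within
$\ell_{j+1}+1$ of an $\ell_j$-singular one. So the largest number of
$\ell_j$-singular sites in $[-2N,2N]$ with mutual distances above $\ell_j^2$ is a
nonincreasing function of $j$, with values in $[1,D_*]$. Choose $j$ such that it
takes the same value $D$ at $j$ and at $j+1$. Put $m_0=\ell_j$ and $m=\ell_{j+1}$,
and take a dyadic $m_1\simeq m_0^{3/\sigma}$. Then $m^\sigma\ge m_1^{D+10}$.

We have found \emph{centers} $x_1<\dots<x_D$ in $[-N^{1-\eps},N^{1-\eps}]$, at least
$m^2/2$ apart, with two properties. Every $m_0$-singular site in $[-2N,2N]$, the
site $0$ among them, is within $m_0^2$ of a center. Every center is within $m+1$ of
an $m$-singular site.

Let $J\subset[-2N+1,2N-1]$ have length at least $m_1$ and distance at least $m_1$
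from the centers. By Lemma~\ref{lem:basic}(a),(c) and \eqref{eq:holder},
\begin{equation}\label{eq:barrier}
 \log\norm{M_J}\ge|J|L(E)-3|J|^{1-\sigma}
 \quad\text{at all real pairs within $e^{-m_1^2}$ of }(\theta,E).
\end{equation}
Call a grid point $a$ a \emph{good left end of length $\ell$} if the vector
$M_{[a,a+\ell]}(\theta,E)\binom01$ has norm at least
$\exp(\ell L(E)-4\ell^{1-\sigma})$. Define good right ends symmetrically. By
\eqref{eq:barrier}, of two adjacent grid points away from the centers at least one
is a good left end, and at least one is a good right end.

Choose grid intervals $B_l$ with endpoints within $1$ of $x_l\pm3m$, and an $N$-box
$\Lambda$ at some $x\in[N/4,3N/4]$, all with good ends of length $C_1m_1$. Here
$C_1$ is a large constant. By Lemma~\ref{lem:basic}(a), $E$ is
$\exp(-m^\sigma)$-resonant in each $B_l$. By Lemma~\ref{lem:transport} we can choose
$x$ so that, for all $\beta\in\mathfrak B$:
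\begin{itemize}
\item Proposition~\ref{prop:translate} applies to $\Lambda$;
\item no eigenvalue of $H_\Lambda(\theta)$ within $\exp(-m^\sigma)$ of $E$ is
unstable;
\item each phase $\theta+x_l\omega$ is $(4m,\delta^{1/2})$-regular.
\end{itemize}
For the last item, let $\cB$ consist of the eigenvalues in $\cE$ of the grid
intervals within $4m'$ of a site of $\Lambda$ whose phase is not
$(4m',\delta^{1/2})$-regular, for all dyadic $m'\le N^{\eps/C}$. By
Lemma~\ref{lem:regular} their mean number is at most $N^{1-\beta/4}$.

For energies within $e^{-m_1^2}$ of $E$, Lemma~\ref{lem:basic}(b) remains valid, up
to a factor $2$, at the sites that are not $m_0$-singular. So along a progression of
step $m_0$ made of such sites, $\norm Y$ first decreases and then increases, both
geometrically. At a good end the decreasing part is over within distance $C_1m_1$.
Hence the normalized eigenfunctions of $H_\Lambda(\theta)$ and $H_{B_l}(\theta)$ with
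such energies satisfy
\begin{equation}\label{eq:decay}
 \norm{Y(t)}\le\exp\bigl(Cm_1-c\min_l|t-x_l|\bigr).
\end{equation}
The same bound holds for $y$ on $\Lambda$.

By Lemma~\ref{lem:repulsion}, $H_{B_l}(\theta)$ has exactly one eigenvalue within
$e^{-m_1^2}$ of $E$. It extends to a branch $\zeta_l$ on $B(\theta,\delta^{1/2})$,
which by regularity stays at distance at least $ce^{-m_1^2}$ from the other
eigenvalues of $H_{B_l}$. Put $\zeta=\zeta_1$. By regularity of $\theta$, all the
$\zeta_l$ agree with $\lambda^{(n)}$ up to $C\exp(-m^\sigma)$ on $B(\theta,r_n)$. The
three circles theorem and Taylor's formula give
\begin{equation}\label{eq:zeta}
 |\zeta_l-\zeta|\le e^{-m_1^4}\text{ on }B(\theta,4\delta),\qquad
 \zeta(\theta+ze)=E+a_e(P)z+o(\delta)\text{ for }|z|\le\delta .
\end{equation}

Next we list finitely many conditions that keep eigenfunctions at the centers. Let
$X$ consist of the centers and the ends of $\Lambda$. The \emph{test functions} are
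the two vectors attached to the good ends of $\Lambda$, and the matrices
$M_{[x-\ell,x+\ell]}$ with $\ell\ge m_1$ dyadic, $x\in\ell\Z\cap\Lambda$ and
$2\ell\le\dist(x,X)\le8\ell$. There are $O(\log N)$ of them. We write $\ell_A$ for the
length of the interval of a test function $A$.

A real pair $(\theta',E')$ with $|\theta'-\theta|\le2\delta$ and
$|E'-E|\le2\delta\log^2N$ is \emph{admissible} if $E'$ is an eigenvalue of
$H_\Lambda(\theta')$ and $\log\norm{A(\theta',E')}\ge\ell_A(L(E)-\gamma/50)$ for all
test functions. It is \emph{tight} if in addition
$|E'-\zeta(\theta')|\le e^{-m_1^3}$.

\begin{lemma}\label{lem:tight}
(a) The normalized eigenfunction of an admissible pair has norm at most $e^{-cm_1}$
outside the $6m_1$-neighborhood of the centers. At most $Cm_1$ admissible pairs
share a phase.

(b) The normalized eigenfunctions of all tight pairs with phases within
$e^{-m_1^3}$ of a given phase lie within $e^{-cm_1}$ of one space of dimension $D$.
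For two such pairs, with eigenfunctions $\psi',\psi''$,
\begin{equation}\label{eq:overlap}
 \bigl|E'-E''-(\theta'-\theta'')\cdot\nabla\zeta(\theta')\bigr|\,
 |\langle\psi',\psi''\rangle|\le e^{-cm_1}|\theta'-\theta''|.
\end{equation}
\end{lemma}

\begin{proof}
(a) If $\dist(t,X)\ge6m_1$, then Lemma~\ref{lem:basic}(b) on one test interval gives
$\norm{Y(t)}\le C\exp(-\gamma\dist(t,X)/24)$. At the ends of $\Lambda$ we have
$\norm Y\le C\exp(-\gamma C_1m_1/2)$, and this controls the points within $6m_1$ of
the ends. The count follows since spectral projections have bounded kernels.

(b) Cut the eigenfunction off at distance $m$ from $x_l$. By \eqref{eq:zeta}, the
result solves the eigenvalue equation of $H_{B_l}$ for $\zeta_l$, at the given
phase, up to $Ce^{-m_1^3}$. As $\zeta_l$ is isolated, it is close to a multiple of
the normalized eigenfunction $\phi_l$. The space we want is the span of the
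$\phi_l$. These have disjoint supports, and
$\langle\phi_l,\nabla_\theta V\phi_l\rangle=\nabla\zeta_l$. Insert this into
$(E'-E'')\langle\psi',\psi''\rangle=\langle\psi',(H(\theta')-H(\theta''))\psi''\rangle$.
\end{proof}

By \eqref{eq:barrier}, the eigenvalues of $H_\Lambda(\theta)$ within
$\frac12e^{-m_1^3}$ of $E$ form tight pairs, so there are at most $D$ of them. Since
$E$ is resonant in each $B_l$, there are exactly $D$, and all lie within
$\exp(-m^\sigma)$ of $E$. Call their branches $\lambda_1,\dots,\lambda_D$, with
$\lambda_1$ the closest to $E$. By \eqref{eq:decay} and Lemma~\ref{lem:repulsion}
they are at least $\exp(-CN^{1-\eps})$ apart at $\theta$. So
Proposition~\ref{prop:translate} provides vectors $p_i$. Since $y$ is $O(e^{-cN})$
near the ends of $\Lambda$, the normalized eigenfunction $\psi_1$ of
$\lambda_1(\theta)$ satisfies
\begin{equation}\label{eq:ypsi}
 |\lambda_1(\theta)-E|\le e^{-cN},\qquad
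 y=\mathrm{const}\cdot\psi_1+O(e^{-cN})\text{ in }L^2(\Lambda).
\end{equation}
For $i\ge2$ we call $s_i=-\log|\lambda_i(\theta)-\lambda_1(\theta)|$ the
\emph{level} of $\lambda_i$.

\subsection*{The continuation}

Let $Y_-$ and $Y_+$ be the solutions equal to $\binom01$ at the left and right end
of $\Lambda$. For $t\le t'$ the Green's function of $H_\Lambda$ is
$G(t,t')=\pm y_-(t)y_+(t')/f_\Lambda$. Hence, at a real phase and an energy with
imaginary part $\exp(-s)$,
\begin{equation}\label{eq:Gbound}
 \norm{Y_-(t)}\norm{Y_+(t')}\le C\exp(s)|f_\Lambda|,\qquad t\le t'.
\end{equation}

\begin{proposition}\label{prop:continue}
Let $\beta\in\mathfrak B$. Suppose we are given a further good left end and good
right end, of length $\ell\in[m_1,K]$. There is a $C$-Lipschitz function
$\tilde\lambda(z)=\zeta(\theta+ze)+o(\delta)$ on $[0,\delta]$ with the following
property. For any $z_1,\dots,z_k\in[\delta/4,\delta/2]$ there are
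$z^*\in[0,\delta]$ and an eigenvalue $E^*$ of $H_\Lambda(\theta^*)$, where
$\theta^*=\theta+z^*e$, such that:
\begin{enumerate}
\item[(a)] $\prod_j(|z^*-z_j|/\delta)\le\exp(-k\log^2N)$ and
$|E^*-\tilde\lambda(z^*)|\le e^{-R}$.
\item[(b)] For $s\in K\Z\cap[0,N]$, the values of $\log\norm{M_I}$
$(I\subset\Lambda)$, $\log\norm{Y_\pm(t)}$ and $\log|f_\Lambda|$ at
$(\theta^*,E^*+i\exp(-s))$ and at $(\theta,\lambda_1(\theta)+i\exp(-s))$ differ by
$O(K)$.
\item[(c)] The eigenvalues $E'$ of $H_\Lambda(\theta^*)$ within $e^{-CK}$ of $E^*$
form tight pairs. Each of them other than $E^*$ has $-\log|E'-E^*|=s_i+O(m_0)$ for
some $i$.
\item[(d)] At $(\theta^*,E^*)$ the vectors attached to the two given ends have norm
at least $e^{\gamma\ell/2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
Continue the germs $E_i(z)=\lambda_i(\theta-p_i+ze)$, $1\le i\le D$, simultaneously
over the disk $|z|<\delta$. On the resulting Riemann surface let $Q_0$ be the
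initial point. Let $\cU$ be the component of $Q_0$ in the set where the following
hold for all $i$ and all $j\ne i$:
\begin{enumerate}
\item[(1)] $|E_i-E|<\delta\log^2N$;
\item[(2)] $\log\norm{A(\theta-p_i+ze,E_i)}>\ell_AL(E)-\gamma\min(\ell_A,K)/100$
for all test functions $A$ and, if $i=1$, for the two additional vectors;
\item[(3)] $|(p_i-p_j)\cdot\nabla\zeta(\theta+ze)|>e^{-m_0}|p_i-p_j|$;
\item[(4)] each $u(\theta+ze,E_1)$, $u\in\cF$, differs by less than $K$ from its
initial value.
\end{enumerate}

\emph{Step 1: Brownian motion from $Q_0$ reaches $|z|=\delta$ inside $\cU$ with
probability at least $1-N^{-c}$.} The process $E_i$ is a time-changed planar Brownian
motion confined to a strip of width $C\delta$. So (1) fails with probability at most
$\exp(-c\log^2N)$. While (1) holds, \eqref{eq:ub} and \eqref{eq:loglip} show that
\[
 \ell_A(L(E)+C\delta\log^3N)+\ell_A^{1-\sigma}-\log\norm A
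\]
is a nonnegative supermartingale. By \eqref{eq:barrier}, \eqref{eq:ypsi} and the
definition of good ends, it starts below $C\ell_A(\delta\log^3N+\ell_A^{-\sigma})$.
This is at most $N^{-c}\min(\ell_A,K)$, so the maximal inequality takes care of (2).
The function $(p_i-p_j)\cdot\nabla\zeta/|p_i-p_j|$ is bounded, and at $z=0$ its
modulus is at least $r/2$ by \eqref{eq:translate} and \eqref{eq:psize}. So in the
same way (3) fails with probability $O(\log^2N/m_0)$. Finally, (4) fails with
probability at most $N^{-\beta/2}$, since $\lambda_1(\theta)$ is not unstable.

\emph{Step 2: the target can be reached.} Let $g$ be the Green's function of $\cU$
with pole $Q_0$. Let $\cR$ be the set of points of $\cU$ with
$z\in[\delta/5,3\delta/5]$ and $g\ge m_1^{-D-1}$. Let $Z$ be the set of real $z$ with
$\prod_j(|z-z_j|/\delta)\le\exp(-k\log^2N)$. We claim that $\cR$ has a point over
$Z$.

The complex lemniscate $\prod_j(\sqrt2|z-z_j|/\delta)\le\exp(-k\log^2N)$ has capacity
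$\delta e^{-\log^2N}/\sqrt2$. If it contains $x+ix'$, then $[x-|x'|,x+|x'|]\subset Z$.
Spread the mass of its equilibrium measure uniformly over these intervals. This
raises the potential by at most a constant. We get a probability measure $\varpi$ on
$Z$ whose Green potential $\Phi$ in the disk $|z|<\delta$ satisfies
$\Phi\le\log^2N+C$ and $\Phi(0)\ge\log(5/3)$. By Step 1, the greatest harmonic
minorant of $\Phi\circ z$ on $\cU$ is at most $N^{-c}\sup\Phi=o(1)$ at $Q_0$. The
Riesz decomposition therefore gives
\[
 \int\sum_{Q\in\cU,\ z(Q)=z}g(Q)\,d\varpi(z)\ge c.
\]
By Lemma~\ref{lem:tight}(a) the sum has at most $(Cm_1)^D$ terms. This proves the
claim. We take $z^*$ and $E^*=E_1$ at such a point.

\emph{Step 3: the relations persist on $\cR$.} On the disk $|z|\le r/4$ about $Q_0$
we have $|E_i-E_1|\le e^{-ch}$ and $|E_1-\zeta(\theta+ze)|\le C\exp(-m^\sigma)$. On
$\cU$ these functions are bounded by $1$, and on the boundary of the small disk
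$g\le\log(4\delta/r)\le C\log^2N$. Compare their logarithms with multiples of $g$ by
the maximum principle. At the points of $\cR$ we obtain
\begin{equation}\label{eq:persist}
 |E_i-E_1|\le\eta:=\exp(-N^{1-\eps/2}),\qquad|E_1-\zeta(\theta+ze)|\le e^{-m_1^4}.
\end{equation}
So the $D$ pairs $(\theta-p_i+ze,E_i)$ are tight. By \eqref{eq:psize},
$|p_i-p_j|\ge\exp(-CN^{1-\eps})$. Hence (3), \eqref{eq:overlap} and
\eqref{eq:persist} show that their eigenfunctions are almost orthonormal. They form
an approximate basis of the space in Lemma~\ref{lem:tight}(b).

\emph{Step 4: $E_1$ is essentially a Lipschitz function of $z$ on $\cR$.} Take two
points of $\cR$, and mark the values at the second by primes. We claim that
$|E_1-E_1'|\le C(|z-z'|+\eta)$. If $|z-z'|\ge\frac12e^{-m_1^3}$, this follows from
\eqref{eq:persist}. Otherwise the two approximate bases are related by an almost
orthogonal matrix. Expanding its determinant, we find a permutation $\pi$ such that
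the $i$th function of the first basis has inner product of modulus at least $c$ with
the $\pi(i)$th function of the second. By \eqref{eq:overlap} and (3), for each $i$,
\[
 E_1-E_1'=(1+o(1))\,(p_{\pi(i)}-p_i)\cdot\nabla\zeta(\theta+ze)+O(|z-z'|+\eta).
\]
The numbers $(p_{\pi(i)}-p_i)\cdot\nabla\zeta$ sum to zero, so one of them is $\ge0$
and one is $\le0$. The claim follows. Define $\tilde\lambda(x)$ as the infimum over
$\cR$ of $E_1+C|x-z|$, truncated so as to stay within $e^{-m_1^4}$ of
$\zeta(\theta+xe)$. It does not depend on the $z_j$, and (a) holds.

\emph{Step 5.} Part (d) follows from (2). Part (b) follows from (4): moving an
endpoint by $K$ changes the logarithm of a norm by $O(K)$, and by \eqref{eq:Gbound}
the truncation at $-C_0N$ does not affect $f_\Lambda$. By \eqref{eq:ub},
\eqref{eq:loglip} and Cauchy's estimate,
$\norm{\partial_EA}\le\exp(\ell_AL(E)+K)$. With (2) this shows that the eigenvalues
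in (c) form tight pairs. The eigenfunction of such an $E'$ has inner product of
modulus at least $c$ with some element of the approximate basis. Then
\eqref{eq:overlap} gives $E'-E_i=(1+o(1))\,p_i\cdot\nabla\zeta(\theta^*)$. Now (c)
follows from (3), \eqref{eq:psize} and \eqref{eq:persist}.
\end{proof}

\section{Elimination of Tunneling}\label{sec:tunneling}

Cut $\Lambda$ at the midpoints between consecutive centers, and let $\chi_l$ be the
indicator of the piece containing $x_l$. Let $\Pi_s$ be the spectral projection of
$H_\Lambda(\theta)$ onto $\lambda_1(\theta)$ and those $\lambda_i(\theta)$ with
$s_i\ge s$. The numbers
\[
 |x_l-x_{l'}|,\qquad s_i,\qquad|s_i-s_j|,\qquad-\log\norm{\chi_l\Pi_s\chi_{l'}}
\]
take at most $4D_*^3$ values, and the intervals $[S,R]$ for different
$\beta\in\mathfrak B$ are disjoint. Fix $\beta\in\mathfrak B$ such that none of these
numbers lies in $[S,R]$.

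The centers now split into \emph{groups} of diameter less than $S$, which are more
than $R$ apart. The same is true of the levels. We say that $\Pi_s$ \emph{mixes} if
$\norm{\chi_l\Pi_s\chi_{l'}}>e^{-S}$ for two centers in different groups. If it does
not mix, then all these norms are below $e^{-R}$.

\begin{proposition}\label{prop:nomix}
The projection onto $\psi_1$ does not mix.
\end{proposition}

\begin{proof}
Suppose that it does.

\emph{Step 1: the level at which mixing starts.} The projection $\Pi_R$ does not
mix. Indeed, let $\chi$ be a smooth step function that switches midway between two
groups. By \eqref{eq:decay}, $\norm{[H,\chi]\Pi_R}\le e^{-cR}$. The eigenvalues in
$\Pi_R$ are at distance at least $e^{-S}/2$ from the others, so
$\norm{[\chi,\Pi_R]}\le e^{-cR}$.

Hence there is a level $\varsigma>R$ such that $\Pi_{\varsigma-S}$ does not mix, while
$\norm{\chi_l\Pi_{\varsigma+S}\chi_{l'}}>e^{-S}$ for some $x_l<x_{l'}$ in different
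groups. Choose a good left end $a$ within $1$ of $x_l+2S$ and a good right end $b$
within $1$ of $x_{l'}-2S$, both of length $C_2S$ with $C_2$ large. Put $I=[a,b]$ and
\[
 U(s)=\log|f_I(\theta,\lambda_1(\theta)+i\exp(-s))|,\qquad
 U^*(s)=\log|f_I(\theta^*,E^*+i\exp(-s))|.
\]
Here $(\theta^*,E^*)$ is any pair produced by Proposition~\ref{prop:continue} for
these ends. We will choose the points $z_j$ in Step 5.

Let $d_j$ be the distances from a real energy $E'$ to the eigenvalues of $H_J$. By
the product formula,
\begin{equation}\label{eq:slope}
 \frac d{ds}\log|f_J(E'+i\exp(-s))|=-\sum_j\frac1{1+d_j^2\exp(2s)}.
\end{equation}
So $\log|f_J|$ is convex in $s$. By interlacing, $H_I(\theta)$ has at most $D+4$
eigenvalues within $\frac12e^{-m_1^3}$ of $E$, and $H_I(\theta^*)$ has at most $D+4$
within $e^{-CK}$ of $E^*$. Therefore $U$ for $s\ge N^{\sigma/2}$, and $U^*$ for
$s\ge K'/2$, are within $O(1)$ of convex piecewise affine functions with bounded
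integer slopes.

\emph{Step 2: $U(\varsigma)\le\varsigma+O(S)$.} The kernel of $\Pi_{\varsigma+S}$ has
modulus at least $e^{-S}/(2N)$ at some point $(t,t')$ in the product of the two
pieces. By \eqref{eq:decay}, $t$ and $t'$ are within $O(S)$ of $a$ and $b$. Take the
energy $\lambda_1(\theta)+i\exp(-s)$ with $s=\varsigma+4S$. The kernels of
$-i\exp(-s)G$ and $\Pi_{\varsigma+S}$ differ by $O(e^{-3S})$. Hence
\[
 \norm{Y_-(a)}\norm{Y_+(b)}\ge\exp(s-CS)|f_\Lambda|.
\]
By \eqref{eq:Gbound} at $(a,a)$ and $(b,b)$ we get
$\norm{Y_-(b)}\norm{Y_+(a)}\le\exp(s+CS)|f_\Lambda|$. The Wronskian of $Y_\pm$ is
$\pm f_\Lambda$, so $|f_\Lambda|\norm{M_I}$ is at most the sum of these two products.
Using \eqref{eq:Gbound} once more we get $U(s)\le s+O(S)$, and the claim follows.

\emph{Step 3: the points $a$ and $b$ both carry spectral weight.} The argument is
written for $(\theta^*,E^*)$; it applies equally to $(\theta,\lambda_1(\theta))$.
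Choose $s\in K\Z$ within $K$ of $\varsigma-K'$. Let $\Pi^*$ be the spectral projection
of $H_\Lambda(\theta^*)$ onto the $\exp(-s)$-neighborhood of $E^*$. By
Proposition~\ref{prop:continue}(c), its eigenvalues are within
$\exp(-\varsigma+2S)$ of $E^*$, and it differs from $-i\exp(-s)G(E^*+i\exp(-s))$ by
$O(e^{-K'/2})$. The same formula at $\theta$ gives $\Pi_{\varsigma-S}$. By
Proposition~\ref{prop:continue}(b), the norms of corresponding blocks of the two
Green's functions agree up to a factor $e^{CK}$.

Let $\chi$ be the sum of the indicators of the pieces in the group of $x_l$. Since
$\Pi_{\varsigma-S}$ does not mix and dominates $\Pi_{\varsigma+S}$, we get
\[
 \norm{\chi\Pi^*(1-\chi)}\le e^{-K'/3},\qquad\norm{\chi\Pi^*\chi}\ge e^{-CK}.
\]
By the first inequality, the eigenvalues of $\Pi^*\chi\Pi^*$ are within $2e^{-K'/3}$
of $0$ or of $1$. By the second, one of them is near $1$. So the range of $\Pi^*$
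contains a unit vector $\varphi$ with $\norm{(1-\chi)\varphi}\le e^{-K'/7}$. In
particular $|\varphi(b)|\le e^{-K'/8}$.

By Lemma~\ref{lem:tight}(a), $\varphi$ is concentrated within $4S$ of $a$. On
intervals of length $O(S)$ it is a solution up to $e^{-R/2}$. So
$|\varphi(a)|+|\varphi'(a)|\ge e^{-CS}$, with $C$ independent of $C_2$. On the other
hand $(\varphi,\varphi')$ is bounded at $a+C_2S$. If $C_2$ is large,
Proposition~\ref{prop:continue}(d) now forces $|\varphi(a)|\ge e^{-C'S}$. The group
of $x_{l'}$ gives a second vector, with the roles of $a$ and $b$ exchanged. Thus the
kernel of $\Pi^*$ restricted to $\{a,b\}$ is a matrix bounded below by $e^{-CS}$.

Let $\mathbf G$ be the restriction of $G(E^*+i\exp(-s))$ to $\{a,b\}$. We conclude
that
\begin{equation}\label{eq:weights}
 \Im\mathbf G\ge\exp(s-CS),\qquad\norm{\mathbf G}\le C\exp(s),
 \qquad0\le s\le\varsigma.
\end{equation}

\emph{Step 4: consequences of \eqref{eq:weights}.} Let $I_\pm$ be the components of
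$\Lambda\setminus I$ and $\mathsf m_\pm$ their Weyl functions. The formula for $G$
gives the standard identities
\begin{equation}\label{eq:weyl}
 \det\mathbf G=\frac{f_{I_-}f_If_{I_+}}{f_\Lambda},\qquad
 -\mathbf G^{-1}=\mathbf m+\begin{bmatrix}\mathsf m_-&0\\0&\mathsf m_+\end{bmatrix},
 \qquad
 \mathbf m=\frac1{f_I}\begin{bmatrix}-u_a(b)&1\\1&-v_a'(b)\end{bmatrix},
\end{equation}
where $\mathbf m$ and $\mathsf m_\pm$ are Herglotz functions. By \eqref{eq:weights},
$\norm{\mathbf G^{-1}}\le\exp(-s+CS)$. The off-diagonal entry gives the level
repulsion inequality
\begin{equation}\label{eq:repel}
 U^*(\varsigma)\ge\varsigma-O(S).
\end{equation}
Next, $\norm{\partial_E\mathbf m}\le C\exp(s)\norm{\Im\mathbf m}\le e^{CS}$, and
$\mathbf m$ is bounded at $s=0$. So $\norm{\mathbf m}\le e^{CS}$. Since $\det M_I=1$,
this means that $\log\norm{M_I}=\log|f_I|+O(S)$ for $0\le s\le\varsigma$, at both
pairs. By Proposition~\ref{prop:continue}(b),
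\begin{equation}\label{eq:close}
 U^*(s)=U(s)+O(K),\qquad s\in K\Z\cap[0,\varsigma].
\end{equation}

By \eqref{eq:weights} and \eqref{eq:weyl},
\[
 \log|f_{I_-}|+\log|f_I|+\log|f_{I_+}|=\log|f_\Lambda|+2s+O(S).
\]
Remove from $[K'/2,\varsigma]$ the $2S$-neighborhoods of the levels. What remains is a
union of at most $D$ intervals, each longer than $R/2$. On each of them the right side
is affine up to $O(S)$, at both pairs, by \eqref{eq:slope} and
Proposition~\ref{prop:continue}(c). The three terms on the left are convex, so each is
affine up to $O(S)$. Hence $U$ and $U^*$ are within $O(S)$ of affine functions with
integer slopes, and by \eqref{eq:close} the slopes are the same. It follows that
\begin{equation}\label{eq:parallel}
 U^*(\varsigma)-U(\varsigma)=U^*(K')-U(K')+O(S).
\end{equation}

Let $-k_0$ be the common slope on the first interval. It is determined by $U$ alone.
At $\theta$ the first interval can be extended down to $s=2S$. At $s=N^{\sigma/2}$,
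Lemma~\ref{lem:basic}(a) and \eqref{eq:holder} give $U(s)\ge|I|L(E)-O(S)$. Therefore
\begin{equation}\label{eq:Ulower}
 U(K')\ge|I|L(E)-k_0K'-O(S).
\end{equation}

\emph{Step 5: choice of $z^*$.} Let $\mathsf E_1(z)<\mathsf E_2(z)<\cdots$ be the
eigenvalues of $H_I(\theta+ze)$. Recall that $a_e(P)\ne0$ and $\cN'(E)>0$. By
\eqref{eq:ids} and \eqref{eq:zeta}, the number of eigenvalues below
$\tilde\lambda(z)$ changes by at least $c\delta|I|$ between $z=\delta/4$ and
$z=\delta/2$. So there are $k\simeq\delta|I|$ indices $j$ for which the Lipschitz
function
\[
 \mathsf E_j+\mathsf E_{j+k_0}-2\tilde\lambda
\]
has a zero $z_j\in[\delta/4,\delta/2]$. Apply Proposition~\ref{prop:continue} with
these points.

Since $U^*$ has slope $-k_0$ on the first interval, $H_I(\theta^*)$ has $k_0$
eigenvalues within $e^{-K'}$ of $E^*$. If $k_0\ge1$, one of them has index at most $j$
or at least $j+k_0$. In either case, and also if $k_0=0$, all of
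$\mathsf E_j(z^*),\dots,\mathsf E_{j+k_0}(z^*)$ lie within $C(|z^*-z_j|+e^{-K'})$ of
$E^*$. Any $k'\ge1$ of these blocks of indices cover at least $k'+k_0$ eigenvalues.
Thus, besides the $k_0$ closest eigenvalues, there are $k$ others whose distances to
$E^*$ are bounded by the numbers $C(|z^*-z_j|+e^{-K'})$.

Integrate \eqref{eq:slope} from $\log(1/\delta)$ to $K'$. Bound the initial value by
\eqref{eq:ub} and \eqref{eq:loglip}. This gives
\[
 U^*(K')\le|I|L(E)+C\delta|I|\log N-k_0K'
 +\sum_j\log\frac{C(|z^*-z_j|+e^{-K'})}{\delta}.
\]
If some $|z^*-z_j|\le e^{-K'}$, the sum is at most $-K'/2$. Otherwise it is at most
$Ck-k\log^2N$, by Proposition~\ref{prop:continue}(a). Note that
$S\ll\delta R\le Ck$ and $k\log^2N\ll K'$. So in both cases \eqref{eq:Ulower} gives
$U^*(K')\le U(K')-\frac12k\log^2N$. By \eqref{eq:parallel} and Step 2,
\[
 U^*(\varsigma)\le\varsigma-\tfrac13k\log^2N.
\]
This contradicts \eqref{eq:repel}.
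\end{proof}

\section{Proof of the Main Result}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
The set $\{L>0\}$ is covered by the interiors of countably many intervals $\cE$, so it
is enough to treat one of them. The first assertion is part of
Corollary~\ref{cor:typical}. For the second, keep the notation of
Sections~\ref{sec:continuation} and~\ref{sec:tunneling}. Let $x_l$ be the center
closest to $0$, and $x_{l'}$ a center closest to $t_0$.

If $|t_0-x_{l'}|\ge S$, then $|y(t_0)|\le e^{-cS}$ by \eqref{eq:decay}. Otherwise
$x_l$ and $x_{l'}$ lie in different groups, because $|t_0|\ge4S$ by \eqref{eq:t0}.
Since $y$ is fixed and polynomially bounded, \eqref{eq:ypsi} gives
$\norm{\chi_l\psi_1}\ge N^{-C}$. By Proposition~\ref{prop:nomix},
$\norm{\chi_l\psi_1}\norm{\chi_{l'}\psi_1}\le e^{-R}$. Using \eqref{eq:ypsi} again we
get $|y(t_0)|\le N^Ce^{-R}$.

In both cases $|y(t_0)|\le\exp(-c|t_0|^{1-2\beta_0})$ for all large $|t_0|$. The
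rational number $\beta_0>0$ can be taken arbitrarily small.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $d\le2$, then $W(P)\ne\R^d$ implies $\dim W(P)\le1$. So the second assertion of
Theorem~\ref{thm:general} holds for $\mu$-almost every state. By Fubini's theorem, for
almost every $\theta$ it holds at $\mu_{\theta+x\omega}$-almost every energy with
$L(E)>0$, for all $x\in\Z$. These measures determine the spectral type of $H(\theta)$,
and almost every energy admits a nonzero polynomially bounded solution
\cite[Sec.~C.5]{Sim82}. Hence in $\{L>0\}$ they are carried by eigenvalues. Each
eigenvalue is an atom of one of them, so each eigenfunction has the stated decay.
\end{proof}

\appendix
\section{Appendix: The Lattice Case}

For \eqref{eq:disc} the proofs are the same, with the following conventions. Put
$Y(t)=(y(t),y(t+1))$, replace integrals in $t$ by sums, and take $\Z$ as the grid. For
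$I=[a,b]$, the operator $H_I$ acts on the sites strictly between $a$ and $b$, and
$f_I=\det(H_I-E)$. The derivative of an eigenfunction at an endpoint is replaced by its
value at the adjacent interior site. The vector attached to an end is the solution that
vanishes there and equals $1$ at that site. Sharp cutoffs may be used. The measure
$\mu_\theta$ is the spectral measure of $\delta_0$, and a bound involving $\norm{Y(t)}$
uses the two sites $t$ and $t+1$.

For \eqref{eq:ldt}--\eqref{eq:holder} in this setting see \cite{GS01} and
\cite[Sec.~2]{GSV16}. In \eqref{eq:weyl}, $\mathbf G^{-1}$ is the Schur complement of
$H_\Lambda-E$ onto $\{a,b\}$. The matrix $\mathbf m$ consists of the corner entries of
$(H_I-E)^{-1}$. Its off-diagonal entries are $1/f_I$, and up to sign its diagonal entries
are entries of the transfer matrix across the interior of $I$, divided by $f_I$. The
functions $\mathsf m_\pm$ absorb the terms $E-V(\theta+a\omega)$ and
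$E-V(\theta+b\omega)$ and remain Herglotz.

\end{document}
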